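\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Lem}[Def]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\Vo}{V^{\circ}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\Df}{Def}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Complete Intersections and Murphy's Law]
{Global Deformations of Complete Intersections \\ and Murphy's Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

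\begin{abstract}
We show that the connected component of a smooth complete intersection in its moduli space can be arbitrarily singular.
In dimensions $2$, $3$ and $4$, every singularity type of finite type over $\Z$ occurs on the Kuranishi space of a canonically polarized manifold that is deformation equivalent to a complete intersection.
In particular, a threefold can be deformation equivalent to a complete intersection without being a limit of complete intersections.
The examples are zero loci of sections of a vector bundle on a weighted cone over the spinor variety.
\end{abstract}

\maketitle

\section{Introduction}
This article concerns the deformations in the large of smooth complete intersections in projective space.
We work over $\C$ and use the following terminology.
\begin{Def}
Two smooth projective varieties are deformation equivalent if they are fibers of a smooth projective family over a connected base.
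Two germs have the same singularity type if their complete local rings become isomorphic after finitely many power series variables are adjoined to each.
\end{Def}
Small deformations of complete intersections are well understood.
By the work of K. Kodaira and D. C. Spencer \cite{KS} and of E. Sernesi \cite{Se}, a smooth complete intersection of dimension at least $2$, other than a K3 surface, has a smooth Kuranishi space, and its small deformations are complete intersections.
Those of a given multidegree therefore fill an open subset of one irreducible component of the moduli space.
The question is what the rest of the connected component looks like: must it be irreducible, and how singular can it be?

For surfaces it can be reducible.
E. Horikawa found a second component for quintic surfaces \cite{Ho}, and C. Peters and H. Sterk found a reducible Hilbert scheme for certain surfaces cut out by quadrics \cite{PS}; see also \cite{DLT} for a recent example of a smooth limit of complete intersection surfaces.
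In dimension at least $3$ the Picard number is $1$, and the known results point in the other direction.
S. Mori constructed smooth limits of hypersurfaces that are not hypersurfaces \cite{Mo}, but these are weighted complete intersections and are unobstructed.
J. C. Ottem and S. Schreieder proved that every projective deformation of a quintic hypersurface of dimension at least $3$ is again a quintic \cite{OS}.
We know of no earlier example of a second component, or of a singular Kuranishi space, in the deformation class of a complete intersection of dimension at least $3$.
Our main result answers the question in dimensions up to $4$.

\begin{Thm}\label{Main}
Let $n\in\{2,3,4\}$, let $T$ be a scheme of finite type over $\Z$ and let $o\in T(\C)$.
There is a smooth $n$-dimensional subvariety $X$ of some $\PP^{\ell}$, with very ample canonical bundle, which has the following properties.
\begin{enumerate}
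\item $X$ and a smooth complete intersection are fibers of one family of smooth subvarieties of $\PP^{\ell}$ over a connected base.
\item The Kuranishi space of $X$ and the Hilbert scheme of $\PP^{\ell}$ at $[X]$ both have the singularity type of $(T_{\C},o)$.
\end{enumerate}
\end{Thm}

In the language of R. Vakil \cite{Va}, deformation classes of complete intersections satisfy Murphy's law.
Vakil proved this law for canonically polarized manifolds in general, starting from abelian covers of blown-up planes, and we use his surfaces as an input.
Our manifolds are diffeomorphic to complete intersections. They are therefore simply connected, and have Picard number $1$ if $n\geq3$.

\begin{Cor}\label{Cor}
Let $n\in\{2,3,4\}$.
\begin{enumerate}
\item There is an $n$-fold which is deformation equivalent to a complete intersection and whose Kuranishi space is everywhere non-reduced. None of its small deformations is a complete intersection.
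\item The deformation class of an $n$-dimensional complete intersection of general type can have arbitrarily many irreducible components, of pairwise different dimensions, through one point.
\end{enumerate}
\end{Cor}

The paper is organized as follows.
Section 2 describes the cone over the spinor variety, graded so that one coordinate $t$ has degree $0$.
The level sets $t=\tau\neq0$ are affine spaces, while $t=0$ is the cone over a Schubert divisor.
In Section 3 we cut this cone by hypersurfaces and by a section of the twisted tautological bundle.
This gives complete intersections for $\tau\neq0$ and smooth varieties of a different kind for $\tau=0$.
Section 4 shows that the family is versal at the latter.
The tautological bundle has non-zero first cohomology, and as a result the base of the family is, up to an affine factor, the scheme of tuples of polynomials equipped with one syzygy.
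In Section 5 we show that this scheme has arbitrary singularities.

Several ingredients are taken from earlier work.
Weighted homogeneous varieties as ambient spaces are due to A. Corti and M. Reid \cite{CR}.
A coordinate of degree $0$ which eliminates variables when it is non-zero is the mechanism of Mori's examples.
Zero loci of homogeneous bundles and sections of Schubert varieties are compared, for Calabi--Yau threefolds, in \cite{IIM}.
The use of Koszul complexes and Bott's theorem to control deformations of zero loci is standard, see for example \cite{Ku}, and the passage from Vakil's surfaces to graded rings appears in \cite{Va,Er}.

\section{The Spinor Variety}

\subsection{A Weighted Cone}
We refer to \cite{Ch} for pure spinors.
Fix $k\geq4$ and a vector space $H$ of dimension $k$, and put
$$
\kappa=\frac{k(k-1)}{2}, \qquad \sigma=\kappa+k .
$$
Consider the non-degenerate quadratic spaces $\C^{2k+1}=H\oplus H^{\vee}\oplus\C$ and $\C^{2k+2}=\C^{2k+1}\oplus\C$.
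The variety $\Sigma$ of isotropic $k$-planes in $\C^{2k+1}$ has dimension $\sigma$.
It is also one of the two families of isotropic $(k+1)$-planes in $\C^{2k+2}$.
The two tautological subbundles fit into an exact sequence
\begin{equation}\label{Taut}
0\longrightarrow U\longrightarrow U'\stackrel{\rho}{\longrightarrow}\OO_{\Sigma}\longrightarrow0,
\end{equation}
where $\rho$ is the last coordinate of $\C^{2k+2}$.
The spinor embedding $\Sigma\subset\PP(\wedge^{\bullet}H)$ is projectively normal, and $\det U^{\vee}=\OO_{\Sigma}(2)$.
Let $V\subset\wedge^{\bullet}H$ be the affine cone over $\Sigma$ and let $\Vo=V\setminus\{0\}$.
We use the same letter for a bundle $\sG$ on $\Sigma$ and its pullback to $\Vo$, so that
$$
H^{q}(\Vo,\sG)=\bigoplus_{l\in\Z}H^{q}(\Sigma,\sG\otimes\OO_{\Sigma}(l)).
$$

Write a point of $V$ as $\psi=(\psi_{0},\dots,\psi_{k})$ with $\psi_{j}\in\wedge^{j}H$, and set $t=\psi_{0}$.
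We let $\Gm$ act with weight $j$ on $\wedge^{j}H$, with weights $1$ and $-1$ on $H$ and $H^{\vee}$, and trivially on the other two summands of $\C^{2k+2}$.
The sequence \eqref{Taut} is equivariant on $\Vo$.
From now on all gradings refer to this action. Thus $\psi_{j}$ has degree $j$ and $\C[V]_{0}=\C[t]$.

We need two standard facts.
First, for $\tau\neq0$ the map $(\psi_{1},\psi_{2})$ identifies $V\cap\{t=\tau\}$ with $H\oplus\wedge^{2}H$.
This is the big cell of $\Sigma$, and over it $U$ projects isomorphically onto $H^{\vee}\otimes\OO$.
Second, the divisor $\{t=0\}\subset\Vo$ is smooth outside
$$
Z=\{\psi_{0}=\psi_{1}=\psi_{2}=0\},
$$
which has codimension $6$ in $\Vo$.
Indeed, $t$ is locally the pfaffian of a generic skew-symmetric matrix of even size, whose corank is the dimension of the intersection of $U'$ with a fixed maximal isotropic subspace, and $Z$ is the locus where this corank is at least $4$.

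\subsection{Cohomology of the Tautological Bundles}

\begin{Lem}\label{Bott}
For $1\leq q\leq\sigma-2$ the groups $H^{q}(\Vo,\sG)$ are given by the following table, in which $0\leq j\leq k$ and $j\neq k-1$.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}\hline
$\sG$ & $\wedge^{j}U^{\vee}$ & $U\cong\wedge^{k-1}U^{\vee}$ & $\End U$ & $U'$ & $T_{\Vo}$\\ \hline
$q=1$ & $0$ & $\C$ & $\C^{2k+1}$ & $0$ & $0$\\ \hline
$q\geq2$ & $0$ & $0$ & $0$ & $0$ & $0$\\ \hline
\end{tabular}
\end{center}
The two non-zero groups are $H^{1}(\Sigma,U)$ and $H^{1}(\Sigma,\End U)$.
Moreover $H^{\sigma-1}(\Vo,\OO)=0$, $H^{0}(\Sigma,\End U)=\C$, and the image of $\rho:H^{0}(\Vo,U')\rightarrow\C[V]$ is the ideal of the vertex.
\end{Lem}
\begin{proof}
For a non-increasing sequence of integers $\alpha_{1},\dots,\alpha_{k}$ put $b_{i}=\alpha_{i}+k-i$.
The sum of the highest weight of $S_{\alpha}U^{\vee}\otimes\OO_{\Sigma}(l)$ and the half-sum of the positive roots of $\so_{2k+1}$ has coordinates $b_{i}+(l+1)/2$.
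By Bott's theorem \cite{Bo}, this bundle is acyclic if $-l-1=b_{i}+b_{i'}$ for some $i\leq i'$.
Otherwise its cohomology is concentrated in degree
$$
q=\#\{(i,i')\mid i\leq i',\ b_{i}+b_{i'}<-l-1\}.
$$
Hence cohomology with $0<q<\sigma$ corresponds to the gaps in the set of sums $b_{i}+b_{i'}$.

For $\wedge^{j}U^{\vee}$ we have $\{b_{i}\}=\{0,\dots,k\}\setminus\{k-j\}$, and there is no gap unless $j=1$ or $j=k-1$.
If $j=1$, the only gap is $2k-1$ and it gives $q=\sigma-1$.
If $j=k-1$, the only gap is $1$. It gives $l=-2$, $q=1$ and the trivial representation, and $\wedge^{k-1}U^{\vee}\otimes\OO_{\Sigma}(-2)=U$.
For the trace-free part of $\End U$ we have $\{b_{i}\}=\{-1,1,2,\dots,k-2,k\}$, and the gaps are $-1$ and $2k-1$.
The first gives $l=0$, $q=1$ and the standard representation, and the second gives $q=\sigma-1$.

The bundle $T_{\Vo}$ has a filtration with quotients $\OO$, $U^{\vee}$ and $\wedge^{2}U^{\vee}$.
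Finally $H^{0}(\Sigma,U')=0$, so the connecting map $H^{0}(\Sigma,\OO_{\Sigma})\rightarrow H^{1}(\Sigma,U)$ of \eqref{Taut} is an isomorphism.
The assertions on $U'$ and $\rho$ follow.
\end{proof}

The Lie algebra $\so_{2k+2}$ acts on $\Sigma$ and on $\Vo$, but this action does not preserve $U$.
Pulling back $U$ by infinitesimal automorphisms, that is, contracting vector fields with its Atiyah class, gives a map
$$
\theta:\so_{2k+2}\longrightarrow H^{1}(\Sigma,\End U).
$$
\begin{Lem}\label{Theta}
The map $\theta$ is surjective.
\end{Lem}
\begin{proof}
The map is $\so_{2k+1}$-equivariant and its target is irreducible, so it suffices to show that $\theta\neq0$.
If $\theta=0$, every element of $\so_{2k+2}$ lifts to an infinitesimal automorphism of $U$, uniquely up to scalars.
The stabilizer of a point then acts on the projectivized fiber of $U$.
This gives a homomorphism $\mathfrak{sl}_{k+1}\rightarrow\mathfrak{pgl}_{k}$ which is non-zero on $\mathfrak{sl}_{k}\subset\so_{2k+1}$.
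That is impossible, because $\mathfrak{sl}_{k+1}$ is simple and has larger dimension than $\mathfrak{pgl}_{k}$.
\end{proof}

\section{A Family Containing Complete Intersections}

\subsection{The Parameter Space}
Fix $n\in\{2,3,4\}$, an integer $N>n$, and positive integers $m$ and $d_{1},\dots,d_{e}$, where
$$
e=\kappa+N-n-1 .
$$
We also put $d_{0}=0$.
Let $S=\C[x_{1},\dots,x_{N}]$ with its standard grading, and consider the graded ring and module
$$
P=\C[V]\otimes S,\qquad Q=H^{0}(\Vo,U')\otimes S .
$$
Their graded pieces are free $\C[t]$-modules of finite rank.
The scheme $\Proj P$ is projective over the $t$-line and contains the smooth open subset
$$
M=\bigl(\Vo\times(\A^{N}\setminus\{0\})\bigr)/\Gm ,
$$
which is a $\Vo$-bundle over $\PP^{N-1}$ and has dimension $\sigma+N$.
An equivariant bundle $\sG$ on $\Vo$ descends to $M$, and $\sG(d)$ denotes its twist by the pullback of $\OO_{\PP^{N-1}}(d)$.

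\begin{Def}
Let $\sP$ be the scheme of tuples $p=(\tau,F,\varepsilon,s)$, where $\tau\in\A^{1}$ and
$$
F_{i}\in P_{d_{i}}/(t-\tau),\quad \varepsilon_{i}\in P_{m-d_{i}}/(t-\tau)\quad(1\leq i\leq e),\qquad s\in Q_{m}/(t-\tau),
$$
subject to the equation $\rho(s)=\sum_{i=1}^{e}\varepsilon_{i}F_{i}$.
Let $\sZ$ be the scheme of tuples $(\varphi,\eta)$, where $\varphi_{i}\in S_{d_{i}}$ and $\eta_{i}\in S_{m-d_{i}}$ for $0\leq i\leq e$, subject to the equation $\sum_{i=0}^{e}\eta_{i}\varphi_{i}=0$.
\end{Def}

\begin{Lem}\label{Product}
The scheme $\sP$ is the product of $\sZ$ and an affine space.
The projection to $\sZ$ satisfies $\varphi_{0}=\tau$, and for $i\geq1$ the forms $\varphi_{i}$ and $\eta_{i}$ are obtained from $F_{i}$ and $\varepsilon_{i}$ by setting $\psi_{1}=\dots=\psi_{k}=0$.
\end{Lem}
\begin{proof}
We have $P=S[t]\oplus P^{+}$, where $P^{+}$ is the ideal generated by the coordinates of $\psi_{1},\dots,\psi_{k}$.
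Write $F_{i}=\varphi_{i}+F_{i}^{+}$ and $\varepsilon_{i}=\eta_{i}+\varepsilon_{i}^{+}$ accordingly.
By Lemma \ref{Bott}, the image of $\rho:Q_{m}\rightarrow P_{m}$ is the free $\C[t]$-module $tS_{m}[t]\oplus P_{m}^{+}$.
We may therefore choose a splitting
$$
Q_{m}\cong\bigl(H^{0}(\Vo,U)\otimes S\bigr)_{m}\oplus S_{m}[t]\oplus P_{m}^{+}
$$
in which $\rho(s_{0},\eta_{0},s^{+})=-t\eta_{0}+s^{+}$.
The $P^{+}$-component of the equation of $\sP$ determines $s^{+}$, and the other component is the equation of $\sZ$.
After choosing $\C[t]$-bases, the remaining coordinates $F_{i}^{+}$, $\varepsilon_{i}^{+}$ and $s_{0}$ range over an affine space.
\end{proof}

We fix this product decomposition, and denote by $\sP_{0}\subset\sP$ the affine space defined by $\varepsilon=0$ and $\eta_{0}=0$.

For $p\in\sP$ let $W_{p}\subset\Proj P$ be the projective scheme defined by $t=\tau$ and $F_{1}=\dots=F_{e}=0$.
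Suppose that $W_{p}\subset M$.
Since $\rho(s)$ vanishes on $W_{p}$, the element $s$ restricts to a section of the rank $k$ bundle $U(m)|_{W_{p}}$.
Let $X_{p}\subset W_{p}$ be its zero scheme.

\begin{Def}
A point $p\in\sP$ is admissible if $W_{p}$ is contained in $M$ and has pure dimension $n+k$, the scheme $X_{p}$ is smooth of pure dimension $n$, and the coordinates $(x,\psi_{1})$ embed $X_{p}$ in $\PP^{\ell}$, where $\ell=N+k-1$.
\end{Def}

These dimensions are the expected ones.
Hence the admissible points form an open subscheme of $\sP$, over which the $W_{p}$ form a flat family and the $X_{p}$ form a smooth family of closed subschemes of $\PP^{\ell}$.

\subsection{Smooth Members}
From now on we take
\begin{equation}\label{Degrees}
(d_{1},\dots,d_{e})=(\underbrace{2,\dots,2}_{\kappa},\underbrace{2k,\dots,2k}_{r},\underbrace{D,\dots,D}_{r'}),
\end{equation}
where $r+r'=N-n-1$, and we assume that
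\begin{equation}\label{Ineq}
k!\mid D,\qquad r'\geq N-\kappa,\qquad r'>n+\sigma .
\end{equation}

\begin{Prop}\label{Exist}
Assume that $m$ is larger than a constant depending only on $k$.
\begin{enumerate}
\item Put $\varphi_{i}=x_{i}^{2}$ for $1\leq i\leq\kappa$, and let $\varphi_{\kappa+1},\dots,\varphi_{\kappa+r}\in S_{2k}$ be arbitrary.
A general point of $\sP_{0}$ with $\tau=0$ and with these values of $\varphi_{1},\dots,\varphi_{\kappa+r}$ is admissible.
\item A general point $p\in\sP_{0}$ is admissible, and $X_{p}\subset\PP^{\ell}$ is a complete intersection of $r$ hypersurfaces of degree $2k$, $r'$ of degree $D$ and $k$ of degree $m-1$.
\end{enumerate}
\end{Prop}
\begin{proof}
(1) The data which are chosen generally are the $F_{i}^{+}$ for $i\leq\kappa+r$, the last $r'$ equations, and $s=s_{0}$.
As $k!$ divides $D$, the forms of degree $D$ have no base point on $\Proj P/(t)$.
The complement of $M$ in this scheme is the union of $\{x=0\}$, of dimension $\sigma-1$, and $\{\psi=0\}=\PP^{N-1}$.
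On the latter the first $\kappa$ equations cut out a set of dimension $N-\kappa-1$.
By \eqref{Ineq} the last $r'$ equations have no common zero on either set, and so $W_{p}\subset M$.

On $M\cap\{t=0\}$ the space $P_{2k}^{+}$ generates $\OO(2k)$, since it contains the coordinates of $\psi_{j}x_{i}^{2k-j}$ for all $j\geq1$.
Likewise $(H^{0}(\Vo,U)\otimes S)_{m}$ generates $U(m)$ as soon as $m$ is at least the largest degree of a finite set of homogeneous sections generating $U$ on $\Vo$.
Let $M_{Z}\subset M$ be the locus where $\psi\in Z$.
Outside $M_{Z}$ the divisor $M\cap\{t=0\}$ is smooth and $P_{2}^{+}$ generates $\OO(2)$.
By Bertini's theorem, $W_{p}\setminus M_{Z}$ and $X_{p}\setminus M_{Z}$ are smooth of pure dimensions $n+k$ and $n$.

The locus $M_{Z}$ has dimension $\sigma+N-6$.
On it the first $\kappa$ equations become $x_{i}^{2}=0$, and they lower the dimension by $\kappa$.
The other $N-n-1$ equations and $s$ still move without base points.
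Therefore
$$
\dim(W_{p}\cap M_{Z})\leq n+k-5,\qquad \dim(X_{p}\cap M_{Z})\leq n-5<0 .
$$

It remains to check the embedding.
The locus in $M$ cut out by $t$, $F_{1},\dots,F_{\kappa+r}$ and $s$ has dimension at most $n+r'$.
Its subschemes of length $2$ which lie in a fiber of $M\rightarrow\PP^{N-1}$ form a family of dimension at most $n+r'+\sigma<2r'$.
Forms of degree $D$ embed these fibers, so each such subscheme imposes $2r'$ independent conditions on the last $r'$ equations.
Hence $X_{p}$ contains none of them, and $x$ alone embeds $X_{p}$.

(2) Admissibility follows from (1) by openness.
For $\tau\neq0$ we have $\Proj P/(t-\tau)=\PP(1^{N+k},2^{\kappa})$, with coordinates $x$, $\psi_{1}$ and $\psi_{2}$, and there $U(m)\cong H^{\vee}\otimes\OO(m-1)$.
The $\kappa$ general equations of degree $2$ express $\psi_{2}$ in terms of $x$ and $\psi_{1}$.
The remaining equations and the $k$ components of $s$ then define $X_{p}$ in $\PP^{\ell}$, and their number is $\ell-n$.
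\end{proof}

Let $\sP^{\circ}$ be the connected component of the admissible locus which contains the admissible points of $\sP_{0}$.
For every $p\in\sP^{\circ}$ the manifold $X_{p}$ is diffeomorphic to the complete intersection above, so it is non-empty, connected and simply connected.
Line bundles on it are determined by their first Chern classes, and hence
\begin{equation}\label{Can}
\omega_{X_{p}}\cong\OO_{X_{p}}(a),\qquad a=2kr+Dr'+k(m-1)-N-k>0 .
\end{equation}

\section{Versality}

In this section $p\in\sP^{\circ}$ is a point with $\tau=0$.
We write $X=X_{p}$, $W=W_{p}$ and $E=U(m)|_{W}$, and we let $\sI\subset\OO_{W}$ be the ideal sheaf of $X$.

\subsection{Vanishing Theorems}
Let $\widehat{W}\subset\Vo\times\A^{N}$ be the zero scheme of $t,F_{1},\dots,F_{e}$.
Since $W\subset M$, this is a $\Gm$-torsor over $W$, and $H^{i}(\widehat{W},\sG)=\bigoplus_{d}H^{i}(W,\sG(d))$.
Put
$$
c=e+1-N=\sigma-n-k .
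$$

\begin{Lem}\label{Restrict}
Let $\sG$ be a $\Gm$-equivariant vector bundle on $\Vo$ which is pulled back from $\Sigma$.
\begin{enumerate}
\item If $i\geq1$ and $H^{q}(\Vo,\sG)=0$ for $i\leq q\leq i+c$, then $H^{i}(\widehat{W},\sG)=0$.
\item If $H^{q}(\Vo,\sG)=0$ for $1\leq q\leq c$, then $H^{0}(\widehat{W},\sG)$ is the quotient of $H^{0}(\Vo,\sG)\otimes S$ by $(t,F_{1},\dots,F_{e})$.
\item If $H^{q}(\Vo,\sG)=0$ for $2\leq q\leq c+1$, then the restriction map $H^{1}(\Vo,\sG)\otimes S\rightarrow H^{1}(\widehat{W},\sG)$ is surjective.
\item There is a constant $d(\sG)$, depending only on $\sG$, such that $H^{i}(W,\sG(-d))=0$ for $0<i<n+k$ and $d\geq d(\sG)$.
\end{enumerate}
\end{Lem}
\begin{proof}
The scheme $\widehat{W}$ has the expected codimension in a smooth variety.
Its Koszul resolution gives a graded spectral sequence
$$
E_{2}^{-j,q}=H_{j}\bigl(t,F_{1},\dots,F_{e};\,H^{q}(\Vo,\sG)\otimes S\bigr)\Longrightarrow H^{q-j}(\widehat{W},\sG),
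$$
where $H_{j}$ is Koszul homology.
We claim that $E_{2}^{-j,q}=0$ for $q\geq1$ and $j>c$.
For $q\geq1$ the $\C[V]$-module $H^{q}(\Vo,\sG)$ is a union of modules of finite length supported at the vertex.
So it is enough to prove the claim with this module replaced by the residue field at the vertex, in which case the group is $H_{j}(0,\varphi_{1},\dots,\varphi_{e};S)$.
As $W$ does not meet $\{\psi=0\}$, the $\varphi_{i}$ generate an ideal of height $N$ in $S$.
The group therefore vanishes for $j>e+1-N=c$.

The claim implies (1), (2) and (3).
If $0<i<n+k$, it shows that only the terms with $0<q<\sigma$ contribute to $H^{i}(\widehat{W},\sG)$.
For these $q$ the space $H^{q}(\Vo,\sG)$ has finite dimension, by Serre vanishing and duality on $\Sigma$.
Since $S$ is non-negatively graded and $d_{0},\dots,d_{e}\geq0$, the lowest degree of $E_{2}^{-j,q}$ is at least that of $H^{q}(\Vo,\sG)$.
This proves (4).
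\end{proof}

Let $\mathfrak{g}=(\so_{2k+2}\otimes S)^{\Gm}$.
Its elements are derivations of $P$ of degree $0$ and define vector fields on $M$.
Each of them sends $t$ to a multiple of $t$, because the image has degree $0$ and is linear in $\psi$.
Pulling back $U$ along these vector fields gives a map $\theta:\mathfrak{g}\rightarrow H^{1}(W,\End E)$.

\begin{Prop}\label{Vanish}
If $m$ is larger than a constant depending only on $k$, the following hold.
\begin{enumerate}
\item For every $d\in\Z$ the map $P_{d}\rightarrow H^{0}(X,\OO_{X}(d))$ is surjective and $H^{1}(X,\OO_{X}(d))=0$.
\item $H^{1}(X,T_{\Vo}|_{X})=0$.
\item The map $\mathfrak{g}\rightarrow H^{1}(W,\sI\otimes E)$, $\xi\mapsto\theta(\xi)\cdot s$, is surjective.
\end{enumerate}
\end{Prop}
\begin{proof}
The scheme $W$ is Cohen--Macaulay and $X$ has codimension $k$ in it.
So $\OO_{X}$ has a Koszul resolution with terms $\wedge^{j}E^{\vee}=(\wedge^{j}U^{\vee})(-jm)$.

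(1) By Lemmas \ref{Bott} and \ref{Restrict}(2), $P_{d}$ surjects onto $H^{0}(W,\OO_{W}(d))$.
It remains to show that $H^{i}(\widehat{W},\wedge^{j}U^{\vee})=0$ when $i\in\{j,j+1\}$ and $i\geq1$.
We apply Lemma \ref{Restrict}(1).
If $j\leq k-1$, the relevant $q$ satisfy $\max(j,1)\leq q\leq k+c\leq\sigma-2$.
The only non-zero group in Lemma \ref{Bott} has $j=k-1$ and $q=1$, and is outside this range.
If $j=k$, the bundle is trivial on $\Vo$ and $1\leq q\leq\sigma-1$, so the groups vanish again.

(2) We need $H^{j+1}(W,\wedge^{j}E^{\vee}\otimes T_{\Vo})=0$ for $0\leq j\leq k$.
For $j=0$ this follows from Lemmas \ref{Bott} and \ref{Restrict}(1).
For $j\geq1$ it follows from Lemma \ref{Restrict}(4), since $j+1<n+k$.

(3) By Lemma \ref{Restrict}(4) we have $H^{j}(W,\wedge^{j}E^{\vee}\otimes E)=0$ for $2\leq j\leq k$.
Hence evaluation at $s$ maps $H^{1}(W,\End E)$ onto $H^{1}(W,\sI\otimes E)$.
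By Lemmas \ref{Bott}, \ref{Theta} and \ref{Restrict}(3), the $S$-linear map $\so_{2k+2}\otimes S\rightarrow H^{1}(\widehat{W},\End U)$ is surjective.
Its degree $0$ part is $\theta:\mathfrak{g}\rightarrow H^{1}(W,\End E)$.
\end{proof}

\subsection{The Kuranishi Space}
We write $\Df(X)$ for the deformation functor of $X$ on local Artin $\C$-algebras.
All deformation functors in this paper have hulls, and a smooth morphism between two of them preserves the singularity type of the hull \cite{Sch1}.

\begin{Thm}\label{Versal}
Let $m$ be as in Propositions \ref{Exist} and \ref{Vanish}.
The germ of $\sP$ at $p$ and the germ of the Hilbert scheme of $\PP^{\ell}$ at $[X]$ are both smooth over $\Df(X)$.
\end{Thm}
\begin{proof}
Let $A'\rightarrow A$ be a small extension with kernel $J$.
Let $(\tau_{A},F_{A},\varepsilon_{A},s_{A})$ be an $A$-point of $\sP$ lifting $p$, with associated schemes $X_{A}\subset W_{A}$, and let $X'$ be a lifting of $X_{A}$ to $A'$.
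We have to lift the $A$-point to an $A'$-point which induces $X'$.

\emph{Step 1: embedding $X'$ in $M$.}
Since $H^{1}(X,\OO_{X})=0$, the isomorphism \eqref{Can} extends to $\omega_{X_{A}/A}\cong\OO_{X_{A}}(a)$.
The obstruction to lifting $\OO_{X_{A}}(1)$ to $X'$ is thus killed by $a$, and so vanishes.
Equivalently, the corresponding $\Gm$-torsor lifts to $X'$.
The obstruction to lifting its equivariant map to $\Vo\times\A^{N}$ lies in
$$
H^{1}\bigl(X,T_{\Vo}|_{X}\oplus\OO_{X}(1)^{\oplus N}\bigr)\otimes J,
$$
which is zero by Proposition \ref{Vanish}.
We obtain a closed embedding $X'\subset M_{A'}$ extending the given one.
The same argument with $\A^{\ell+1}$ in place of $\Vo\times\A^{N}$ proves the assertion about the Hilbert scheme.

\emph{Step 2: lifting $W_{A}$.}
The function $t$ restricts to a constant $\tau'\in A'$ on $X'$.
An arbitrary lift of $F_{A,i}$ restricts on $X'$ to an element of $H^{0}(X,\OO_{X}(d_{i}))\otimes J$.
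By Proposition \ref{Vanish}(1) we can correct it to a lift $F_{i}'$ vanishing on $X'$.
The equations $t-\tau',F_{1}',\dots,F_{e}'$ define a flat lifting $W'$ of $W_{A}$ which contains $X'$.

\emph{Step 3: lifting the section.}
The ideal of $X'$ in $W'$ is flat over $A'$ and surjects onto the ideal of $X_{A}$ in $W_{A}$.
Hence $s_{A}|_{W_{A}}$ lifts locally to sections of $U(m)|_{W'}$ which vanish on $X'$.
Their differences define a class
$$
\mathrm{ob}\in H^{1}(W,\sI\otimes E)\otimes J .
$$
An element $\xi\in\mathfrak{g}\otimes J$ defines an automorphism of $M_{A'}$ which is the identity over $A$.
It moves the pair $X'\subset W'$ to another pair as in Step 2, without changing the abstract lifting $X'$.
Moving the pair amounts to keeping it fixed and changing the lifting $U(m)|_{W'}$ of $U(m)|_{W_{A}}$ by $\pm\theta(\xi)$.
This changes $\mathrm{ob}$ by $\pm\theta(\xi)\cdot s$.
By Proposition \ref{Vanish}(3) we may therefore assume that $\mathrm{ob}=0$.
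Then there is a global section $s'$ of $U(m)|_{W'}$ which lifts $s_{A}|_{W_{A}}$ and vanishes on $X'$.
By Nakayama's lemma its zero scheme is $X'$.

\emph{Step 4: lifting the point of $\sP$.}
Choose a lift $\tilde{s}\in(Q_{m}\otimes A')/(t-\tau')$ of $s_{A}$.
The difference $s'-\tilde{s}|_{W'}$ lies in $H^{0}(W,U'(m))\otimes J$.
By Lemma \ref{Restrict}(2) for $U'$ we may correct $\tilde{s}$ so that $\tilde{s}|_{W'}=s'$.
Choose lifts $\varepsilon_{i}'$ of the $\varepsilon_{A,i}$.
The element $\rho(\tilde{s})-\sum\varepsilon_{i}'F_{i}'$ lies in $P_{m}/(t)\otimes J$ and vanishes on $W$.
By Lemma \ref{Restrict}(2) for $\OO$ it lies in $(F_{1},\dots,F_{e})\otimes J$, so we may correct the $\varepsilon_{i}'$ to make it zero.
Now $(\tau',F',\varepsilon',\tilde{s})$ is the required $A'$-point.
\end{proof}

\section{Murphy's Law}

\subsection{A Single Syzygy}
By Theorem \ref{Versal} and Lemma \ref{Product} it remains to study the singularities of $\sZ$.
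A deformation of an ideal is flat exactly when all the syzygies of its generators lift.
We show that one syzygy of large degree is enough to test this.
For a graded algebra $B$ we write $\Df^{\mathrm{gr}}(B)$ for the functor of its flat graded deformations.

\begin{Prop}\label{Syzygy}
Let $\varphi_{0}=0$, and let $\varphi_{i}\in S_{d_{i}}$ for $1\leq i\leq h$ be forms which do not involve $x_{N-1}$ and $x_{N}$.
Put $B=S/(\varphi_{1},\dots,\varphi_{h})$, and define $\sZ_{h}$ in the same way as $\sZ$, using only the indices $0,\dots,h$.
For every sufficiently large $m$ there is a point $(\varphi,\eta)\in\sZ_{h}$ at which the germ of $\sZ_{h}$ admits a smooth morphism to $\Df^{\mathrm{gr}}(B)$.
\end{Prop}
\begin{proof}
Let $\zeta_{1},\dots,\zeta_{u}$ be homogeneous generators of the module of syzygies of $\varphi=(\varphi_{0},\dots,\varphi_{h})$, of degrees $\delta_{1},\dots,\delta_{u}$.
Choose $\delta>\max\delta_{j}$, assume $m\geq(u+1)\delta$, and put
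$$
g_{j}=x_{N-1}^{j\delta}\,x_{N}^{m-\delta_{j}-j\delta},\qquad \eta=\sum_{j=1}^{u}g_{j}\zeta_{j}.
$$
The ring $B$ is a polynomial ring in $x_{N-1}$ and $x_{N}$ over a graded subring.
The exponents of $x_{N-1}$ occurring in $g_{j}B_{\delta_{j}}$ lie in $[j\delta,(j+1)\delta)$.
Hence the map
\begin{equation}\label{Inj}
\bigoplus_{j}B_{\delta_{j}}\longrightarrow B_{m},\qquad(\beta_{j})\mapsto\sum_{j} g_{j}\beta_{j}
\end{equation}
is injective.

We claim that for every $A$-point $(\varphi_{A},\eta_{A})$ of $\sZ_{h}$ lifting $(\varphi,\eta)$, the algebra $B_{A}=(S\otimes A)/(\varphi_{A})$ is flat over $A$.
By induction, let $A'\rightarrow A$ be a small extension with kernel $J$, let $(\varphi',\eta')$ be an $A'$-point, and assume the claim for its reduction to $A$.
Then the $\zeta_{j}$ lift to syzygies $\zeta_{A,j}$ of $\varphi_{A}$.
These generate the syzygy module of $\varphi_{A}$, whose reduction to $\C$ is that of $\varphi$.
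So $\eta_{A}=\sum g_{A,j}\zeta_{A,j}$ for suitable lifts $g_{A,j}$ of $g_{j}$.
Choose homogeneous lifts $\zeta_{j}'$ and $g_{j}'$ to $A'$.
Then $\beta_{j}=\zeta_{j}'\cdot\varphi'$ lies in $S_{\delta_{j}}\otimes J$, and $\eta'=\sum g_{j}'\zeta_{j}'+\gamma$, where $\gamma$ has coefficients in $J$.
The equation $\eta'\cdot\varphi'=0$ reads
$$
\sum_{j}g_{j}\beta_{j}+\gamma\cdot\varphi=0 .
$$
By the injectivity of \eqref{Inj}, every $\beta_{j}$ lies in $(\varphi)\otimes J$.
Thus every $\zeta_{j}'$ can be corrected to a syzygy of $\varphi'$, and the claim follows.

The claim defines a morphism to $\Df^{\mathrm{gr}}(B)$.
To see that it is smooth, let $B'$ be a flat graded lifting of $B_{A}$.
Lift the variables $x_{i}$ to $B'$.
By flatness the $\varphi_{A,i}$ lift to generators $\varphi_{i}'$ of the kernel of $S\otimes A'\rightarrow B'$, and the syzygy $\eta_{A}$ lifts to a syzygy of $\varphi'$.
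\end{proof}

\subsection{Graded Algebras with Prescribed Deformations}
We use the following theorem.

\begin{Thm}[R. Vakil {\cite[Theorem 1.1, M2a, and Section 4]{Va}}]
Let $T$ be a scheme of finite type over $\Z$ and let $o\in T(\C)$.
There is a smooth complex projective surface $Y$, with $\omega_{Y}$ very ample and $H^{1}(Y,\OO_{Y})=0$, whose Kuranishi space has the singularity type of $(T_{\C},o)$.
\end{Thm}

Let $\OO_{Y}(1)$ be a large power of $\omega_{Y}$.
By Serre vanishing and duality we may assume that $H^{1}(Y,\OO_{Y}(j))=0$ for all $j$ and that $H^{1}(Y,T_{Y}(j))=0$ for $j<0$.
By \cite{Mu} we may also assume that
$$
R=\bigoplus_{j\geq0}H^{0}(Y,\OO_{Y}(j))=\C[y_{1},\dots,y_{\nu}]/(f_{1},\dots,f_{r}),
$$
where the $y_{i}$ have degree $1$ and the $f_{i}$ are quadrics.
For $N\geq\kappa+\nu+2$ we define
\begin{equation}\label{Phi}
\varphi_{i}=x_{i}^{2}\quad(1\leq i\leq\kappa),\qquad
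\varphi_{\kappa+i}=f_{i}(x_{\kappa+1}^{k},\dots,x_{\kappa+\nu}^{k})\quad(1\leq i\leq r),
\end{equation}
and $B=S/(\varphi_{1},\dots,\varphi_{\kappa+r})$.

\begin{Prop}\label{Graded}
The hull of $\Df^{\mathrm{gr}}(B)$ has the singularity type of $(T_{\C},o)$.
\end{Prop}
\begin{proof}
Let $R_{A}$ be a graded deformation of $R$ and put $Y_{A}=\Proj R_{A}$.
As $H^{1}(Y,\OO_{Y})=0$, the sheaf $\OO_{Y_{A}}(1)$ is a power of $\omega_{Y_{A}/A}$, and $R_{A}$ is its section ring.
For any lifting of $Y_{A}$, the section ring of the same power is a flat lifting of $R_{A}$, because all $H^{1}(Y,\OO_{Y}(j))$ vanish.
So $\Df^{\mathrm{gr}}(R)\rightarrow\Df(Y)$ is smooth.

Since $R$ is normal with an isolated singularity, $T^{1}(R,R)$ embeds in the first cohomology of the tangent sheaf of the punctured cone \cite{Sch2}.
The degree $j$ part of this cohomology is $H^{1}$ of an extension of $T_{Y}(j)$ by $\OO_{Y}(j)$.
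Hence $T^{1}(R,R)$ vanishes in negative degrees.

Now multiply the grading of $R$ by $k$.
Then
$$
B=R[x_{1},\dots,x_{N}]/(x_{1}^{2},\dots,x_{\kappa}^{2},\ x_{\kappa+1}^{k}-y_{1},\dots,x_{\kappa+\nu}^{k}-y_{\nu})
$$
is a graded complete intersection over $R$.
It is a free $R$-module, with a basis consisting of $1$ and monomials of positive degree.
Thus $T^{i}(R,B)=T^{i}(R,R)\otimes_{R}B$, and the map
\begin{equation}\label{Ti}
T^{i}(R,R)_{0}\longrightarrow T^{i}(R,B)_{0}
\end{equation}
is bijective for $i=1$ and injective for $i=2$.

Let $\mathscr{D}$ be the functor of graded deformations $R_{A}\rightarrow B_{A}$ of the homomorphism $R\rightarrow B$.
The algebra $B_{A}$ is the quotient of $R_{A}[x]$ by a lift of the regular sequence above, and such a sequence lifts over any lifting of $R_{A}$.
So $\mathscr{D}\rightarrow\Df^{\mathrm{gr}}(R)$ is smooth.

To see that $\mathscr{D}\rightarrow\Df^{\mathrm{gr}}(B)$ is smooth as well, we use the standard obstruction theory \cite[III.2]{Il}.
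Suppose that $B_{A}$ lifts to $B'$ over a small extension.
The obstruction to lifting $R_{A}$ then maps to zero under \eqref{Ti} for $i=2$, so there is a lifting $R'$.
The obstruction to extending the homomorphism to $R'\rightarrow B'$ lies in $T^{1}(R,B)_{0}\otimes J$, where $J$ is the kernel of the extension.
By \eqref{Ti} for $i=1$ it can be removed by changing $R'$.

The functors $\Df^{\mathrm{gr}}(B)$, $\mathscr{D}$, $\Df^{\mathrm{gr}}(R)$ and $\Df(Y)$ therefore have hulls of the same singularity type.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{Main}]
Given $(T,o)$, take $R$ as above. This fixes $\nu$ and $r$.
We choose the other parameters in the following order.
\begin{enumerate}
\item Take $k\geq4$ with $\kappa\geq r+n+1$.
\item Take $N\geq\kappa+\nu+2$ such that $r'=N-r-n-1>n+\sigma$, and define $\varphi_{1},\dots,\varphi_{\kappa+r}$ by \eqref{Phi}.
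\item Take $m$ large enough for Propositions \ref{Exist} and \ref{Vanish}, and for Proposition \ref{Syzygy} with $h=\kappa+r$.
\item Take a multiple $D>m$ of $k!$.
\end{enumerate}
The first choice gives $r'\geq N-\kappa$, so \eqref{Ineq} holds.
Since $D>m$, we have $S_{m-D}=0$, and $\sZ$ is the product of $\sZ_{h}$ and an affine space.
By Lemma \ref{Product}, $\sP\cong\sZ_{h}\times\A^{b}$ for some $b$.

By Proposition \ref{Exist}(1) there is a point $p_{0}=((\varphi,0),v)\in\sP^{\circ}$ with $\tau=0$.
Let $\eta$ be the syzygy of Proposition \ref{Syzygy} and put $p_{\lambda}=((\varphi,\lambda\eta),v)$.
For small $\lambda\neq0$ this point lies in $\sP^{\circ}$, and it also has $\tau=0$.
Let $X=X_{p_{\lambda}}$.
Its canonical bundle is very ample by \eqref{Can}.
The family over $\sP^{\circ}$ contains both $X$ and a smooth complete intersection, by Proposition \ref{Exist}(2).

Rescaling $\eta$ is an automorphism of $\sZ_{h}$.
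So by Propositions \ref{Syzygy} and \ref{Graded}, the germ of $\sP$ at $p_{\lambda}$ has the singularity type of $(T_{\C},o)$.
By Theorem \ref{Versal}, so do the Kuranishi space of $X$ and the Hilbert scheme at $[X]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
For (1) take $T=\Spec\Z[z]/(z^{2})$.
The Kuranishi space of $X$ is non-reduced at every point near the origin.
By openness of versality all small deformations of $X$ are obstructed, whereas smooth complete intersections of general type are unobstructed \cite{Se}.
For (2) take for $T$ a union of independent linear subspaces of dimensions $1,2,\dots,j$, and for $o$ the origin.
The group $\mathrm{Aut}(X)$ is finite, so the moduli space has components of $j$ different dimensions through $[X]$.
\end{proof}

The proof shows that $X$ may be taken arbitrarily close to $X_{p_{0}}$, which is a smooth limit of complete intersections.
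The hypothesis $n\leq4$ is used in Proposition \ref{Exist}, to avoid the singular locus of the Schubert divisor.
We do not know whether Theorem \ref{Main} holds for $n\geq5$.
Our complete intersections have large codimension, and the argument says nothing about Mori's question \cite{Mo,OS} on limits of hypersurfaces of prime degree.

\end{document}
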